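# Sparse Asymptotic PCA in Polynomial Time: Exact Limits for Extracting Sparse and Other Non-Gaussian Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse asymptotic principal component analysis seeks the factor that explains the most variance while being active on only a fraction δ of the dates. We determine how well this problem can be solved in polynomial time, for every δ and every fixed number of factors, assuming the randomized Exponential Time Hypothesis. The optimal approximation ratio is the value of a variational problem in fixed dimension, and it is asymptotic to 2δ log(1/δ) as δ → 0. This is one case of a general theorem. For every continuous criterion of the empirical distribution of the factors, we identify the best value that can be guaranteed in polynomial time as a function of the optimum. One algorithm attains this curve for all criteria, and its guarantee is unconditional. As consequences, we obtain an exact computational boundary for testing in mixing time series, and we show that an expectation criterion admits an approximation scheme only when it is quadratic.

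## 1 Introduction

Large panels of economic and financial series are commonly summarized by a few latent factors, estimated by the asymptotic principal component analysis (APCA) of Connor and Korajczyk (1986). Such factors are hard to interpret, so one often asks for more than high variance. Gao (2024) asks that a factor vanish on most dates, which lets its active dates be matched with events. For a $T\times N$ panel $X$, the leading factor solves

$$\max\{v'XX'v/T:\ |v|=1,\ \|v\|_0\le\delta T\},\tag{1}$$

with $\delta\in(0,1)$ fixed. Gao proves that the global maximizer is consistent for pervasive factors, notes that (1) is NP-hard, and computes with the truncated power method of Yuan and Zhang (2013).

A pervasive factor is already visible to ordinary PCA. Sparsity matters most when the eigenvalues do not single out the factor, and there the main question is how much of the optimum in (1) any efficient method can recover. The same question arises throughout projection pursuit (Friedman and Tukey, 1974; Huber, 1985), where factors are chosen to be sparse, clustered, independent or predictive.

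Only partial answers have been published. Truncating the leading eigenvector recovers a fraction δ of the optimum. For a penalized version of (1), d'Aspremont, Bach and El Ghaoui (2014) obtain bounds by Gaussian rounding of a semidefinite relaxation. Chan, Papailiopoulos and Rubinstein (2016) give a $T^{-1/3}$ approximation and show that some ratio below one is NP-hard. Under the Small Set Expansion Hypothesis, they exclude every constant ratio when δ is unrestricted. Berthet and Rigollet (2013) derive statistical lower bounds from the planted clique conjecture. Exact thresholds are known for certain norms (Briët, Regev and Saket, 2015), and algorithmic thresholds have been studied for projection pursuit on random data (Huang, Sellke and Sun, 2026). For criteria that reward sparsity, wide gaps remain; see Hopkins and Tiegel (2026). We know of no δ for which the optimal ratio in (1) had been identified.

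This paper answers the question for all continuous criteria at once. Informally, an efficient method can recover a conditional mean and a conditional covariance of the optimal factors. In the worst case it must replace everything else by Gaussian noise.

We make three contributions. First, we give an algorithm that attains the resulting curve on every panel. Second, we prove that the curve cannot be improved, under a standard worst-case hypothesis. Third, we specialize to (1). If $\rho(\delta)$ is the share of a Gaussian's variance carried by its largest fraction δ of absolute values, then the optimal ratio $\alpha_1(\delta)$ satisfies

$$\frac{\rho(\delta)}{1+\rho(\delta)-\delta}\ \le\ \alpha_1(\delta)\ <\ \rho(\delta).$$

At the sparsity selected in Gao's stock return study, 211 of 3273 days, the optimal ratio lies between 0.26 and 0.34. Truncation guarantees about 0.064.

Several ideas are borrowed. The form of the result, with one algorithm optimal for a whole class, follows Raghavendra (2008). The algorithm combines multicalibration (Hébert-Johnson et al., 2018), its use for many losses at once (Gopalan et al., 2022), and matrix multiplicative weights (Arora and Kale, 2016). Diakonikolas et al. (2025) enlarge a subspace using moments on cells in Gaussian multi-index models. Our lower bound starts from Harrow and Montanaro (2013). Its closest predecessor is Barak et al. (2012), who used that theorem to show that the largest fourth moment of a projection is hard to approximate. An exact curve requires control of whole conditional distributions.

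Section 2 defines the curve and the algorithm. Section 3 states the general results, Section 4 treats sparse factors, and Section 5 concludes. All proofs are in the Supplement.

**Notation.** We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms. A *frame* is an element of $O(N,r)=\{U\in\mathbb R^{N\times r}:U'U=I_r\}$. The symbol $\mathbb E_t$ denotes the average over $t=1,\dots,T$.

## 2 Model and Methodology

### 2.1 Model Setup

The panel $X$ has rows $x_t\in\mathbb R^N$ and is scaled so that $\Sigma=X'X/T\preceq I$. The number of factors $r\le N$ is fixed. A loading frame $U\in O(N,r)$ produces the factors $U'x_t$.

Each date may also carry a label $\ell_t$ from a fixed finite set, such as an event type or a discretized forecast target. Accordingly, every random vector below carries a label, which linear maps leave unchanged. A single label gives the unsupervised case.

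For random vectors in $\mathbb R^k$, define

$$d_0(\xi,\tilde\xi)=\inf E\min\{1,\ |\xi-\tilde\xi|+1(\ell\ne\tilde\ell)\},\qquad d(\xi,\tilde\xi)=d_0(\xi,\tilde\xi)+\|E\xi\xi'-E\tilde\xi\tilde\xi'\|,$$

where the infimum is over couplings. Thus $d$ measures weak convergence together with convergence of second moments. Let $\mathcal P_k$ be the set of laws with $E\xi\xi'\preceq2I$.

An *index* is a function $J:\mathcal P_r\to\mathbb R$. For a random vector $\xi\in\mathbb R^k$ with $k\ge r$, put

$$\operatorname{val}(\xi)=\max_{U\in O(k,r)}J(U'\xi).$$

We regard $x_t$ as a random vector by drawing $t$ uniformly, and write $\operatorname{val}(X)$ for its value.

### 2.2 Pairs and Their Gaussian Twins

A *pair* is a random vector $(h,y)\in\mathbb R^r\times\mathbb R^q$, with $0\le q\le r$, on a finite probability space. It comes with a random variable $\omega$ that determines $h$ and the label, and it satisfies

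$$E(y\mid\omega)=0,\qquad Ehh'\preceq I,\qquad Eyy'\preceq I.$$

Let $\Gamma(\omega)=E(yy'\mid\omega)$ and $m=r^2$. The *Gaussian twin* of the pair is $(h,\tilde y_1,\dots,\tilde y_m)$, where the $\tilde y_i$ are independent $N(0,\Gamma(\omega))$ given $\omega$. Define

$$\Psi(c)=\inf\{\operatorname{val}(\text{twin}):\ \operatorname{val}(\text{pair})\ge c\},\tag{2}$$

with $\inf\emptyset=\infty$. This function is nondecreasing and does not involve $N$ or $T$. For one factor it compares two planar laws, those of $(h,y)$ and $(h,\Gamma^{1/2}g)$, with $g$ an independent standard normal.

### 2.3 Estimation Procedure

The algorithm explores a tree, with an accuracy parameter $\eta\in(0,1)$. A node $(\mathcal A,q,H)$ consists of:

- a subspace $\mathcal A\subset\mathbb R^N$ of dimension $a\ge r$, with projector $P$;
- an integer $0\le q\le\min(r,N-a)$;
- a symmetric operator $H$ on the space of $N\times q$ matrices with columns in $\mathcal A^\perp$.

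We identify symmetric operators with their quadratic forms. Nodes with $q=0$ have no children. When $q\ge1$, let $Z$ be the centered Gaussian $N\times q$ matrix with covariance operator

$$C=q\,e^H/\operatorname{tr}e^H,\qquad\text{and put}\qquad \Gamma_t=E(Z'x_tx_t'Z).$$

Let $z$, an $N\times q$ matrix, be a unit leading eigenvector of $C$.

Call a date *extreme* if $|Px_t|^2+\operatorname{tr}\Gamma_t>(a+q)/\eta$. By Markov's inequality, at most a fraction η of the dates are extreme. Partition the dates into *cells* as follows. Extreme dates are grouped by label. The other dates are grouped by label and by the position of $(Px_t,\Gamma_t)$ in a grid of cubes of diameter η in $\mathcal A\times\mathbb R^{q\times q}$. Let $\mathcal F\subset\mathbb R^T$ be spanned by the cell indicators and the coordinates of $Px_t$, with norm $(\mathbb E_tb_t^2)^{1/2}$.

The *linear tests* of the node are the columns of $z$ and the vectors $\mathbb E_t(b_tx_t)$, for $b$ in a $1/2$-net of the unit sphere of $\mathcal F$. Each has norm at most one.

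The *quadratic tests* are the following forms in $W=(w_1,\dots,w_q)$:

$$\mathbb E_t\{b_t(w_i'x_t)(w_j'x_t)\},\qquad \pm w_i'w_j,\qquad -\langle z,W\rangle^2.$$

Here $i,j\le q$, and $b$ ranges over the $\pm1$ sequences that are constant on cells. Each form has operator norm at most one.

**Algorithm 1** (Calibrated subspace search).

1. Start from all nodes in which $\mathcal A$ is spanned by the first $r$ coordinate vectors and $H=0$.
2. For each linear test $v$ with $|v-Pv|\ge\eta$ and each admissible $q'$, create the child $(\mathcal A+\operatorname{span}v,\ q',\ 0)$. Call this an *enlargement*.
3. For each quadratic test $Q$, create the child $(\mathcal A,\ q,\ H+\eta Q/(2r))$. Call this an *update*.
4. Explore all paths with at most $r\eta^{-4}$ enlargements and at most $4r^2\eta^{-2}\log(rN)$ consecutive updates.
5. At each node, draw independent copies $Z_1,\dots,Z_m$ of $Z$. Evaluate $J$ on an η-net of the $r$-frames in the span of $\mathcal A$ and the columns of the $Z_i$. If $q=0$, use $\mathcal A$ alone.
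6. Output the best frame found, $\widehat U$.

For fixed η, the dimensions of the subspaces, the numbers of cells and the numbers of children are bounded. The depth is $O(\log N)$, so the running time is polynomial. The tree and the candidate frames do not depend on $J$.

Throughout, matrix exponentials, spectral decompositions and normal variables are computed to polynomially many bits. The estimates below have constant slack that absorbs these errors.

## 3 Theoretical Properties

**Assumption 1.** The index $J$ is uniformly continuous on $(\mathcal P_r,d)$.

**Assumption 2.** No randomized algorithm decides the satisfiability of 3-CNF formulas with $n$ clauses in time $2^{o(n)}$ with error probability at most $1/3$.

Assumption 1 covers the sparse variance in (1). It also covers $E\varphi(\ell,\xi)$ for every Lipschitz $\varphi$, and so includes Lipschitz contrasts for independent components and Lipschitz losses in multi-index regression. Since $\mathcal P_r$ is totally bounded by Lemma 1, $J$ can be evaluated to any fixed accuracy from a finite table. Assumption 2 is the randomized Exponential Time Hypothesis (Impagliazzo, Paturi and Zane, 2001). It is used only for lower bounds.

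**Theorem 1.** *Let Assumption 1 hold. For every $\varepsilon>0$ there is $\eta>0$ such that, on every panel, Algorithm 1 returns with probability at least $0.9$ a frame satisfying*

$$J(\widehat U'x_t)\ \ge\ \Psi(\operatorname{val}(X)-\varepsilon)-\varepsilon.$$

**Theorem 2.** *Let Assumptions 1 and 2 hold, let $\Psi(c)<\infty$, and let $\varepsilon,\gamma>0$. No randomized algorithm running in time $\exp\{(\log L)^{2-\gamma}\}$ on inputs of length $L$ distinguishes, with error at most $1/3$, between*

$$\operatorname{val}(X)\ge c-\varepsilon\qquad\text{and}\qquad\operatorname{val}(X)\le\Psi(c)+\varepsilon.$$

**Remark 1.** Consider the supremum of the values that polynomial-time methods can guarantee on all panels with $\operatorname{val}(X)\ge c$. By the two theorems, it lies between the one-sided limits $\Psi(c-)$ and $\Psi(c+)$. It therefore equals $\Psi(c)$ at every continuity point.

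The first consequence singles out PCA, allowing for a linear term, among expectation criteria.

**Corollary 1.** *Let $J(\xi)=E\varphi(\xi)$, where $\varphi:\mathbb R^r\to\mathbb R$ is a quadratic form plus a Lipschitz function. Under Assumption 2, $\operatorname{val}(X)$ can be approximated to every fixed additive accuracy in randomized polynomial time if and only if $\varphi$ is a polynomial of degree at most two.*

The curve is also a statistical boundary for dependent data.

**Assumption 3.** The process $(\ell_t,x_t)$ is strictly stationary, with strong mixing coefficients $\alpha(k)\le e^{-k}$. Its marginal $x$ satisfies $Exx'\preceq I$ and $\max_iEx_i^6\le K$.

**Corollary 2.** *Let Assumptions 1 and 3 hold. Fix $b<c$, and test $\operatorname{val}(x)\le b$ against $\operatorname{val}(x)\ge c$ from $T=N^\kappa$ dates, where $\kappa\ge3$ is a fixed integer and $N\to\infty$.*

*(i) A uniformly consistent test exists.*

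*(ii) If $b<\Psi(c-)$, a uniformly consistent polynomial-time test exists.*

*(iii) If $b>\Psi(c+)$, $K$ is large enough and Assumption 2 holds, no such polynomial-time test exists, even for independent dates.*

## 4 An Application to Sparse Factors

For a scalar random variable $\xi$, define the *sparse variance*

$$S_\delta(\xi)=\max\{E(b\xi^2):0\le b\le1,\ Eb\le\delta\}=\min_{\kappa\ge0}\{\delta\kappa+E(\xi^2-\kappa)_+\},\tag{3}$$

where $b$ ranges over random weights. In this section $J(\xi)=\sum_{j\le r}S_\delta(\xi_j)$.

Maximizing $J(U'x_t)$ is equivalent to minimizing $\|X-FU'\|_F^2$ over frames $U$ and factor matrices $F$ with at most $\delta T$ nonzero entries per column. For $r=1$, $\operatorname{val}(X)$ is the optimum in (1). Rounding $\delta T$ to an integer changes the value by a factor $1+O(1/T)$, which we ignore.

Let $g$ be standard normal with density $\phi$, and let $P(|g|>z_\delta)=\delta$. Put

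$$\rho=\rho(\delta)=S_\delta(g)=\delta+2z_\delta\phi(z_\delta),\qquad \alpha_r(\delta)=\inf\frac{\operatorname{val}(\text{twin})}{\operatorname{val}(\text{pair})},$$

where the infimum is over pairs of positive value.

**Theorem 3.** *Fix $\delta\in(0,1)$ and $r\ge1$.*

*(i) For every $\varepsilon>0$, the ratio $\alpha_r(\delta)-\varepsilon$ is attainable in randomized polynomial time. Under Assumption 2, the ratio $\alpha_r(\delta)+\varepsilon$ is not.*

*(ii) We have*

$$\frac{\rho}{(1+\sqrt\rho)^2}\le\alpha_r(\delta)\le\rho,\qquad \frac{\rho}{1+\rho-\delta}\le\alpha_1(\delta)<\rho.$$

*In particular, $\alpha_r(\delta)\sim2\delta\log(1/\delta)$ as $\delta\to0$.*

*(iii) For $r=1$, $\lim_{c\uparrow1}\Psi(c)=\rho$.*

**Remark 2.** (i) The lower bound for $\alpha_1(\delta)$ exceeds δ for every δ, so eigenvector truncation is never optimal. The strict upper bound shows that the natural guess $\rho$ is also wrong.

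(ii) Part (iii) concerns panels in which a sparse factor explains nearly the whole leading eigenvalue, with no eigenvalue gap assumed. In that limit, the optimal ratio is exactly $\rho(\delta)$.

## 5 Conclusion

For a fixed number of factors, formula (2) describes what polynomial-time factor extraction can guarantee under any continuous criterion. In particular, it gives the approximation threshold of sparse APCA at every fixed sparsity fraction.

The results have limits. The lower bounds assume the Exponential Time Hypothesis and do not establish NP-hardness. The hard panels are strongly dependent across series, so better guarantees remain possible under restrictive noise models. The constant $\alpha_r(\delta)$ is characterized variationally, and we have no closed form for it. Finally, the exponent in the running time of Algorithm 1 grows very quickly with the accuracy, so a practical method attaining the curve remains to be found.

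## Supplementary Material: Mathematical Proofs

We begin with two general lemmas.

**Lemma 1.** *Let $\xi,\tilde\xi$ have laws in $\mathcal P_k$.*

*(a) If $\|A\|\le1$, then $d(A'\xi,A'\tilde\xi)\le d(\xi,\tilde\xi)$. Hence $\operatorname{val}$ has the same modulus of continuity as $J$.*

*(b) If the vectors are coupled with equal labels, then $d(\xi,\tilde\xi)\le4(E|\xi-\tilde\xi|^2)^{1/2}$.*

*(c) For every $\gamma>0$ there are finitely many functions $\varphi_i(\ell,\cdot)$, 1-Lipschitz with values in $[0,1]$ and independent of the two laws, such that*

$$d_0(\xi,\tilde\xi)\le\gamma+\max_i|E\varphi_i(\ell,\xi)-E\varphi_i(\tilde\ell,\tilde\xi)|.$$

*In particular, $\mathcal P_k$ is totally bounded.*

**Proof.** Part (a) is immediate, and (b) follows from Cauchy–Schwarz. By Kantorovich duality, $d_0$ is a supremum over functions of the kind in (c). Markov's inequality reduces to a fixed ball, and there the Arzelà–Ascoli theorem gives a finite net. ∎

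**Lemma 2.** *Let Assumption 3 hold, and let $T\to\infty$ with $T\ge N^3$. Then $\|\Sigma-Exx'\|$ and $\sup_{U\in O(N,r)}d(U'x_t,U'x)$ tend to zero in probability, uniformly over the processes allowed. Here $U'x_t$ has the empirical law.*

**Proof.** Products of two coordinates are bounded in $L^3$. By Davydov's covariance inequality, each entry of $\Sigma$ has variance $O(1/T)$. Thus $E\|\Sigma-Exx'\|_F^2=O(N^2/T)$.

Fix $U$ and a function $\varphi_i$ from Lemma 1. By the Bernstein inequality for bounded, geometrically mixing sequences (Merlevède, Peligrad and Rio, 2009, Theorem 1), the average $\mathbb E_t\varphi_i(\ell_t,U'x_t)$ deviates from its mean by more than γ with probability at most $2\exp(-c_\gamma T/\log^2T)$. Take a union bound over a γ-net of $O(N,r)$, which has $e^{O(N)}$ points. When $\|\Sigma\|\le2$, both the average and its mean are $\sqrt2$-Lipschitz in $U$. Lemma 1(c) finishes the proof. ∎

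### Analysis of the algorithm

Fix an optimal frame $U_*$. Given $\mathcal A$, let the columns of $W_*$ be the left singular vectors of $(I-P)U_*$ with singular values at least η. Call a node *settled* if $q$ is the number of these columns and, when $q\ge1$,

$$|W_*'v|\le\eta\ \text{ for all linear tests }v,\qquad Q(W_*)-EQ(Z)\le\eta\ \text{ for all quadratic tests }Q.\tag{4}$$

**Lemma 3.** *The tree contains a settled node.*

**Proof.** Follow a path that always takes the correct $q$ and moves along a violated test.

If $|W_*'v|>\eta$, then $\eta<|v-Pv|\le1$. The enlargement increases $\|PU_*\|_F^2$ by

$$\frac{|U_*'(I-P)v|^2}{|(I-P)v|^2}\ \ge\ \eta^2|W_*'v|^2\ \ge\ \eta^4.$$

Since $\|PU_*\|_F^2\le r$, there are at most $r\eta^{-4}$ enlargements.

Between enlargements, $W_*$ is fixed and $\|W_*\|_F^2=q$. The potential

$$\Phi(H)=\log\operatorname{tr}e^H-H(W_*)/q$$

is nonnegative, and $\Phi(0)\le\log(rN)$. Put $\kappa=\eta/(2r)$. We have $e^{\kappa Q}\preceq I+\kappa Q+\kappa^2I$ and $EQ(Z)=\operatorname{tr}(QC)$. For a violated quadratic test, the Golden–Thompson inequality therefore gives

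$$\Phi(H+\kappa Q)-\Phi(H)\le\frac\kappa q\{EQ(Z)-Q(W_*)\}+\kappa^2\le-\frac{\eta^2}{4r^2}.$$

The path thus ends within the limits of Step 4. ∎

**Proof of Theorem 1.** Work at a settled node. The symbols $O(\cdot)$ and $o(1)$ refer to $\eta\to0$ and are uniform over panels.

Choose $R\in O(N,r)$ with columns in $\mathcal A$ whose range contains that of $PU_*$. Put $h_t=R'x_t$ and $y_t=W_*'x_t$. The part of $U_*$ outside the range of $(R,W_*)$ has operator norm below η. So $U_*$ is within $O(\eta)$ of $(R,W_*)A$ for some $A\in O(r+q,r)$, and Lemma 1 gives

$$\operatorname{val}(h_t,y_t)\ge\operatorname{val}(X)-o(1).\tag{5}$$

If $q=0$, then $h_t$ is a pair equal to its own twin, and Step 5 attains its value up to $o(1)$. Assume from now on that $q\ge1$.

*Step 1: consequences of (4).* A bar denotes the average over the cell containing $t$. By the linear tests, the projection onto $\mathcal F$ of each coordinate of $y_t$ has norm at most $2\eta$. Hence

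$$\mathbb E_t|\bar y_t|^2=O(\eta^2),\qquad\|\mathbb E_th_ty_t'\|=O(\eta).\tag{6}$$

The first two kinds of quadratic test, with the signs chosen cell by cell, give

$$\mathbb E_t\|\overline{yy'}_t-\bar\Gamma_t\|=O(\eta),\qquad\|EZ'Z-I_q\|=O(\eta).\tag{7}$$

The columns of $z$ are linear tests, so $|\langle z,W_*\rangle|\le r\eta$. The last quadratic test then gives

$$\|C\|=E\langle z,Z\rangle^2\le\eta+r^2\eta^2.\tag{8}$$

*Step 2: a pair.* Draw $\omega=t$ uniformly, and draw $t'$ uniformly from the cell of $t$. Set

$$h=h_t,\qquad y=y_{t'}-\bar y_t.$$

This is a pair, with $\Gamma(t)=\overline{yy'}_t-\bar y_t\bar y_t'$.

Compare it with $(h_{t'},y_{t'})$, which has the law of $(h_t,y_t)$. The labels agree, and $|h_t-h_{t'}|\le\eta$ unless $t$ is extreme. By (6), the $d_0$ distance is $O(\eta)$. Again by (6), the second moment matrices differ by $O(\eta)$. So (5) yields

$$\operatorname{val}(\text{pair})\ge\operatorname{val}(X)-o(1).\tag{9}$$

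*Step 3: the twin.* Let $F=(R,Z_1,\dots,Z_m)$, and let $\xi=F'x_t$ with both $t$ and the $Z_i$ random. Given $t$, the last $m$ blocks of $\xi$ are independent $N(0,\Gamma_t)$.

On dates that are not extreme, $\|\Gamma_t-\bar\Gamma_t\|\le\eta$. By (6) and (7), $\mathbb E_t\|\bar\Gamma_t-\Gamma(t)\|=O(\eta)$. Couple $\xi$ and the twin through the same standard normals, and use $\|A^{1/2}-B^{1/2}\|\le\|A-B\|^{1/2}$ for positive semidefinite $A,B$. This gives $d_0(\xi,\text{twin})=O(\sqrt\eta)$.

Both second moment matrices are block diagonal. Their first blocks agree, and the others differ by $\mathbb E_t\{\bar\Gamma_t-\Gamma(t)\}$. Therefore $d(\xi,\text{twin})=O(\sqrt\eta)$.

*Step 4: one draw suffices.* Since $\Sigma\preceq I$, each average $\mathbb E_t\varphi_i(\ell_t,F'x_t)$ is 1-Lipschitz in $(Z_1,\dots,Z_m)$. By the Gaussian Poincaré inequality and (8), its variance is $O(\eta)$. The entries of $F'F$ and $F'\Sigma F$ have gradients with bounded second moments, so their variances are also $O(\eta)$.

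By (7), Lemma 1(c) and Chebyshev's inequality, two things hold with probability $1-o(1)$. First, $F'F=I+o(1)$. Second, the empirical law of $F'x_t$ is within $o(1)$ of the twin.

On this event, $F(F'F)^{-1/2}$ is an orthonormal system in the subspace searched in Step 5, and its factors are also within $o(1)$ of the twin. Hence $J(\widehat U'x_t)\ge\operatorname{val}(\text{twin})-o(1)$. Together with (9) and (2), this proves the theorem. ∎

### The lower bound

We use two published results.

**Fact A** (Harrow and Montanaro, 2013, Sections 3 and 4; see also Barak et al., 2012). *Fix $\beta\in(0,1)$. From a 3-CNF formula with $n$ clauses one can compute, in time $\exp(\sqrt n\operatorname{polylog}n)$, a Hermitian operator $0\preceq\Omega_0\preceq I$ on $\mathbb C^{D_0}\otimes\mathbb C^{D_0}$ with the following property. The maximum of $\langle\psi_1\otimes\psi_2,\Omega_0(\psi_1\otimes\psi_2)\rangle$ over unit vectors equals $1$ if the formula is satisfiable, and is at most β otherwise.*

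This is the acceptance operator of their two-prover protocol for 3-SAT, after amplification.

For a standard Gaussian vector $G$, let $I_j$ be the linear isometry from symmetric $j$-tensors onto the $j$-th Wiener chaos. It is determined by $I_j(v^{\otimes j})=\mathrm{He}_j(v'G)/\sqrt{j!}$ for unit $v$. For $1\le l<j$, let $k^{[l]}$ be the matrix obtained from a $j$-tensor $k$ by using its first $l$ indices as the row index.

**Fact B** (Nualart and Peccati, 2005; Peccati and Tudor, 2005). *Fix $j_0$. For $2\le j\le j_0$, let $k_{j,n}$ be symmetric $j$-tensors, in any dimension, with $\|k_{j,n}\|_F\to\sigma_j$. Suppose that $\|k_{j,n}^{[l]}(k_{j,n}^{[l]})'\|_F\to0$ for all $1\le l<j$. Then the variables $I_j(k_{j,n})$ converge jointly to independent $N(0,\sigma_j^2)$ variables.*

**Lemma 4.** *In Fact A one may instead take a real symmetric operator $0\preceq\Omega\preceq I$ on $\mathbb R^D\otimes\mathbb R^D$. In the satisfiable case, $\Omega(w\otimes w)=w\otimes w$ for some unit $w$. Otherwise, $\langle a\otimes b,\Omega(a\otimes b)\rangle\le\beta$ for all unit $a,b$.*

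**Proof.** Let $\mathcal H=\mathbb C^{D_0}\otimes\mathbb C^{D_0}$. The Hermitian operators on $\mathcal H$ form a real Euclidean space $\mathbb R^D$, whose complexification is $\mathcal H\otimes\bar{\mathcal H}$. On two copies of this complexification, let $\Omega_0$ act on the first factor $\mathbb C^{D_0}$ of the first copy and the second factor of the second copy. Let $\Omega$ be the real part of this operator in a real orthonormal basis.

Taking the real part preserves the quadratic form on real vectors. On a unit product vector, that form is an average of values of $\Omega_0$ on unit product vectors, which gives the bound β. In the satisfiable case, take $w=\chi\otimes\bar\chi$ with $\chi=\psi_1\otimes\psi_2$. ∎

Let $\mathbb R_0^p$ be the space of vectors in $\mathbb R^p$ with zero sum, and put $s_i=\sqrt p\,(e_i-\mathbf 1/p)$. If τ is uniform on $\{1,\dots,p\}$, then $s_\tau$ has mean zero and identity covariance on $\mathbb R_0^p$. Every centered function of τ is linear in $s_\tau$.

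**Lemma 5.** *Fix $p\ge2$ and $\eta>0$. From a formula with $n$ clauses one can construct, in time $\exp(\sqrt n\operatorname{polylog}n)$, a Euclidean space $V$ with $\dim V\ge n$ and a random linear map $Y:V\to\mathbb R_0^p$. Its entries are polynomials of bounded degree in independent standard normals, and the following hold.*

*(a) For every matrix $A$, the variable $\langle A,Y\rangle$ has mean zero and variance $\|A\|_F^2$.*

*(b) If the formula is satisfiable, then $E|Yu-s_\tau|^2\le\eta$ for some unit $u\in V$ and some uniformly distributed function τ of the normals.*

*(c) If it is not, then $d_0(\langle A,Y\rangle,N(0,\|A\|_F^2))\le\eta$ whenever $\|A\|_F\le1$.*

**Proof.** For a standard Gaussian $g\in\mathbb R^p$, let $\tau(g)=\arg\max_i|g_i|$. For $a\in\mathbb R_0^p$, the function $a's_{\tau(g)}$ is even and centered. Its chaos expansion therefore has the form

$$a's_{\tau(g)}=\sum_{j\ge2}I_j(\kappa_ja)$$

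for linear maps $\kappa_j$.

The quadratic form $a\mapsto\|\kappa_ja\|_F^2$ is invariant under permutations of coordinates. On $\mathbb R_0^p$ it must therefore equal $\pi_j|a|^2$, where $\pi_j\ge0$ and $\sum_j\pi_j=1$. In other words, all centered functions of τ put the same share of their variance in each chaos. Write $\kappa_j=\sqrt{\pi_j}L_j$ with $L_j$ an isometry, omitting indices with $\pi_j=0$. Choose $j_0$ so that $\pi=\sum_{j\le j_0}\pi_j$ satisfies $2p(1-\sqrt\pi)\le\eta/2$.

Take $\Omega$ from Lemma 4, with β to be fixed below. Compress $\Omega\otimes I^{\otimes(j-2)}$ to the symmetric $j$-tensors over $\mathbb R^D$. Let $V_j$ be the span of the eigenvectors of this compression with eigenvalues at least $1-\beta$, and put $V=\bigoplus_{j\le j_0}V_j$. With a standard Gaussian $G\in\mathbb R^p\otimes\mathbb R^D$, define

$$a'Yv=\sum_{j\le j_0}I_j(L_ja\otimes v_j),\qquad a\in\mathbb R_0^p,\ v=(v_j)\in V.$$

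Here $L_ja\otimes v_j$ is a symmetric $j$-tensor over $\mathbb R^p\otimes\mathbb R^D$. Part (a) holds because $L_j$ and $I_j$ are isometries and different chaoses are orthogonal.

*Satisfiable case.* We have $w^{\otimes j}\in V_j$, and $Gw$ is standard Gaussian in $\mathbb R^p$. Take $u=(\sqrt{\pi_j/\pi}\,w^{\otimes j})_j$. Then $a'Yu$ is $\pi^{-1/2}$ times the truncated expansion of $a's_{\tau(Gw)}$. Consequently,

$$E|Yu-s_{\tau(Gw)}|^2=2(p-1)(1-\sqrt\pi)\le\eta/2.$$

The eigenvalue $1$ is separated from the cutoff $1-\beta$. Finite precision therefore leaves $w^{\otimes j}$ arbitrarily close to the computed $V_j$, and (b) follows.

*Unsatisfiable case.* We can write $\langle A,Y\rangle=\sum_jI_j(k_j)$, with $k_j\in L_j\mathbb R_0^p\otimes V_j$ and $\sum_j\|k_j\|_F^2=\|A\|_F^2$. Fix $k=k_j$ and $1\le l<j$. Let $\tilde\Omega$ be $\Omega$ acting on the $\mathbb R^D$ factors in positions $l$ and $l+1$. By symmetry and the definition of $V_j$,

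$$\|(I-\tilde\Omega)k\|_F^2\le\langle k,(I-\tilde\Omega)k\rangle\le\beta\|k\|_F^2.$$

Let $a$ and $b$ be unit tensors on the first $l$ and the last $j-l$ positions. Expand them in orthonormal bases of the factors on which $\tilde\Omega$ does not act, with coefficients $a_i,b_{i'}\in\mathbb R^D$. By Lemma 4,

$$\|\tilde\Omega(a\otimes b)\|_F^2\le\sum_{i,i'}\langle a_i\otimes b_{i'},\Omega(a_i\otimes b_{i'})\rangle\le\beta.$$

Together these give $|\langle k,a\otimes b\rangle|\le2\sqrt\beta\|k\|_F$. Hence

$$\|k^{[l]}(k^{[l]})'\|_F\le\|k^{[l]}\|\,\|k\|_F\le2\sqrt\beta.$$

Suppose that (c) failed along some sequence of formulas and matrices with $\beta\to0$. Pass to a subsequence along which all the norms $\|k_j\|_F$ converge. Fact B then gives a contradiction. So (c) holds for some β depending only on $j_0$ and η.

Finally, append $n$ independent standard Gaussian columns to $Y$. This preserves (a)–(c) and ensures $\dim V\ge n$. ∎

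**Proof of Theorem 2.** Choose a pair with $\operatorname{val}(\text{pair})\ge c$ and $\operatorname{val}(\text{twin})\le\Psi(c)+\varepsilon/4$. Round the conditional probabilities of $y$ given ω to multiples of $1/p$, then recenter $y$ and shrink it slightly. For large $p$, this produces a pair for which both values have changed by at most $\varepsilon/4$. We may then write

$$y=M_\omega s_\tau,\qquad M_\omega M_\omega'=\Gamma(\omega),$$

with τ uniform and independent of ω. These objects are constants of the reduction.

Given a formula, take $Y$ from Lemma 5, independent of ω. For an orthonormal basis $v_1,\dots,v_\nu$ of $V$, define

$$x=(h,\ M_\omega Yv_1,\ \dots,\ M_\omega Yv_\nu)\in\mathbb R^N,\qquad N=r+q\nu,$$

with the label determined by ω. By Lemma 5(a),

$$Exx'=\operatorname{diag}(Ehh',E\Gamma,\dots,E\Gamma)\preceq I.$$

Suppose the formula is satisfiable. The vector $(h,M_\omega Yu)$ is the image of $x$ under a map with orthonormal rows. By Lemma 5(b), it is within $\sqrt{r\eta}$ of the pair in $L^2$. So $\operatorname{val}(x)\ge\operatorname{val}(\text{pair})-o(1)$ as $\eta\to0$.

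Suppose the formula is unsatisfiable. Any frame $U$ gives

$$U'x=A'h+\sum_{i\le\nu}B_i'M_\omega Yv_i,\qquad A'A+\sum_iB_i'B_i=I_r.$$

The $\nu\times qr$ matrix with rows $\operatorname{vec}(B_i)'$ has rank at most $m=r^2$. After an orthogonal change of basis in $V$, which preserves the constraint, only $B_1,\dots,B_m$ are nonzero. By Lemma 5(c) and the Cramér–Wold theorem, $(Yv_1,\dots,Yv_m)$ is within $o(1)$ of a standard Gaussian in $d_0$, uniformly over formulas and orthonormal systems. Its second moments are exactly those of that Gaussian. So $(h,M_\omega Yv_1,\dots,M_\omega Yv_m)$ is within $o(1)$ of the twin in $d$, and

$$\operatorname{val}(x)\le\operatorname{val}(\text{twin})+o(1).$$

Fix η so that both errors are at most $\varepsilon/4$. By Gaussian hypercontractivity, the coordinates of $x$ have sixth moments bounded by a constant. Draw $T=\max(N^3,T_0)$ independent copies of $x$, for a large constant $T_0$. Shrink them slightly and round them to rationals. By Lemma 2, with probability at least $0.99$ the resulting panel satisfies $\Sigma\preceq I$ and $|\operatorname{val}(X)-\operatorname{val}(x)|\le\varepsilon/4$.

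The construction takes time $\exp(\sqrt n\operatorname{polylog}n)$, which also bounds $L$. An algorithm as in the theorem, repeated a constant number of times, would decide satisfiability in time $2^{o(n)}$. This contradicts Assumption 2. ∎

### Proofs of the consequences

**Proof of Corollary 1.** If $\varphi$ has degree at most two, then $J$ depends only on the first two moments. These agree for $(h,y)$ and $(h,\tilde y_1)$. Hence $\Psi(c)\ge c$, and Theorem 1 applies.

Otherwise, $\varphi$ is not such a polynomial on some ball. Let $b$ be its residual after projection onto these polynomials, in $L^2$ of the standard Gaussian measure restricted to the ball. Extend $b$ by zero. For small $\theta>0$, the law with density $1+\theta b$ relative to $N(0,I_r)$ has mean zero and identity covariance. Its $\varphi$-mean exceeds the Gaussian one.

Let $y$ have this law, and let $\omega=h\sim N(0,I_r)$ be independent of $y$. The twin is standard Gaussian, so its value is strictly below that of $(h,y)$. The gap survives a fine discretization, and Theorem 2 applies. ∎

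**Proof of Corollary 2.** Divide $X$ by $\max(1,\|\Sigma\|)^{1/2}$. By Lemma 2, $\operatorname{val}(X)-\operatorname{val}(x)\to0$ in probability, which gives (i).

For (ii), run Algorithm 1 $N$ times, and compare the best value with a threshold strictly between $b$ and $\Psi(c-)$.

For (iii), choose $c'>c$ with $\Psi(c')<b$. Use the vector $x$ from the proof of Theorem 2, with $c'$ in place of $c$ and with ε small. Its value is at least $c$ for satisfiable formulas and at most $b$ otherwise. Since $b<c$, the pair has $q\ge1$, so $N\ge n$. Applying the test to $N^\kappa$ independent copies would decide satisfiability in time $2^{o(n)}$. ∎

**Proof of Theorem 3.** On $\mathcal P_1$, formula (3) can be written as

$$S_\delta(\xi)=E\xi^2-\max_{0\le\kappa\le2/\delta}\{E\min(\xi^2,\kappa)-\delta\kappa\}.$$

So Assumption 1 holds. Also, $\sqrt{S_\delta}$ is a norm, and $\delta E\xi^2\le S_\delta(\xi)\le E\xi^2$. If $g$ is independent of $(\mu,\sigma)$, then $\mu+\sigma g$ and $\mu-\sigma g$ have the same law. The triangle inequality and the weight $1(|g|>z_\delta)$ give

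$$S_\delta(\mu+\sigma g)\ge\max\{S_\delta(\mu),\ \rho E\sigma^2\}.\tag{10}$$

*(i)* Rescale the panel so that $1/2\le\|\Sigma\|\le1$. Then $\operatorname{val}(X)\ge\delta/2$. Since $\Psi(c)\ge\alpha_r(\delta)c$ for $c>0$, Theorem 1 gives the algorithm. For hardness, choose a pair whose ratio is below $\alpha_r(\delta)+\varepsilon/2$. Apply Theorem 2 at $c=\operatorname{val}(\text{pair})$, with a sufficiently small additive error.

*(ii), general $r$.* Take any frame for the pair, and apply the same frame to $(h,\tilde y_1)$. A factor $\mu+\zeta$ of the pair, with $\mu$ linear in $h$ and $\zeta$ linear in $y$, becomes $\mu+\sigma g$ with $E\sigma^2=E\zeta^2$. By (10),

$$\sqrt{S_\delta(\mu+\zeta)}\le\sqrt{S_\delta(\mu)}+\sqrt{E\sigma^2}\le(1+\rho^{-1/2})\sqrt{S_\delta(\mu+\sigma g)}.$$

This proves the lower bound.

For the upper bound, take $h=0$ and ω constant. Let $y$ have $r$ independent coordinates, each equal to $\pm\delta^{-1/2}$ with probability $\delta/2$ per sign and to zero otherwise. The pair has value $r$ and its twin has value $r\rho$. The asymptotic formula follows from $\rho\sim\delta z_\delta^2\sim2\delta\log(1/\delta)$.

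*(ii), lower bound for $r=1$.* The ratio is invariant under scaling, and it equals one if $y=0$. So assume $Ey^2=1$. Put $A=S_\delta(h)$ and $B=Eh^2\le A/\delta$.

Let $\xi$ be a unit linear combination of $h$ and $y$, and let $b$ be an optimal weight in (3). If $S_\delta(\xi)>0$, put $v=b\xi/\sqrt{Eb\xi^2}$. Then $Ev^2\le1$ and $(Evh)^2\le A$. Since $h$ and $y$ are orthogonal, Bessel's inequality gives

$$S_\delta(\xi)=(Ev\xi)^2\le(Evh)^2+(Evy)^2\le1+(Evh)^2(1-1/B)\le1+(A-\delta)_+.$$

The final bound is trivial if $h=0$. By (10), the twin has value at least $\theta=\max(A,\rho)$. The ratio is thus at least $\theta/(1+\theta-\delta)\ge\rho/(1+\rho-\delta)$.

*(ii), strict upper bound for $r=1$.* Let $\xi_a=a+\sqrt{1-a^2}\,g$. We claim that $S_\delta(\xi_a)<\rho$ for $0<a\le1$. This is clear for $a=1$.

For $a<1$, the log ratio of the densities of $\xi_a^2$ and $g^2$ at $s$ is $c_0+\log\cosh(c_1\sqrt s)-c_2s$, with $c_1,c_2>0$. It is strictly concave, and the two variables have equal means. The difference of the densities therefore has sign pattern $-,+,-$. Integrating twice gives $E(\xi_a^2-\kappa)_+<E(g^2-\kappa)_+$ for every $\kappa>0$. Taking $\kappa=z_\delta^2$ in (3) proves the claim.

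Now let ω be constant, and let $\mathcal E$ be an event of probability δ. Up to a common scaling, take

$$h=\sqrt{1+\eta},\qquad y=\frac{1_{\mathcal E}-\delta}{\sqrt{\delta(1-\delta)}}.$$

With $v=1_{\mathcal E}/\sqrt\delta$, the pair has value at least $(Evh)^2+(Evy)^2=1+\delta\eta$. The square root of the twin's value is at most

$$\max_{0\le a\le1}\{\sqrt{S_\delta(\xi_a)}+\eta a/2\}.$$

By the claim, the maximizers tend to zero as $\eta\to0$. So the twin has value at most $\rho+o(\eta)$, and the ratio is below $\rho$ for small η.

*(iii)* The example with $h=0$ gives $\Psi(c)\le\rho$ for $c\le1$. Conversely, suppose that $S_\delta(a_1h+a_2y)\ge1-\varepsilon$ with $a_1^2+a_2^2=1$.

If $a_2^2\ge\sqrt\varepsilon$, then $Ey^2\ge1-\sqrt\varepsilon$. By (10), the twin has value at least $\rho(1-\sqrt\varepsilon)$.

Otherwise, $\sqrt{S_\delta(h)}\ge\sqrt{1-\varepsilon}-\varepsilon^{1/4}$, and the twin has value at least $S_\delta(h)$. Letting $\varepsilon\to0$ proves (iii). ∎
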